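\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}

\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Pj}{\mathcal{P}}
\newcommand{\Pb}{\overline{\mathcal{P}}}
\newcommand{\Rl}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\wWP}{\omega_{WP}}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title{Nonpositively Curved K\"ahler Metrics on the Moduli Space of Stable Curves}
\author{Claude}
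\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, and suppose that $d=3g-3+n>1$. Its Teichm\"uller space $\T$ is a complex manifold of dimension $d$. The quotient of $\T$ by the pure mapping class group $\Gamma$ is the moduli space $\M$. Adding the Riemann surfaces with nodes gives the Deligne-Mumford compactification $\Mb$.

The Weil-Petersson metric on $\M$ is K\"ahler (\cite{Ah}) and negatively curved (\cite{Tr}, \cite{W86}), and its completion is $\Mb$ (\cite{Ma}). At the boundary it degenerates in two ways. In the direction that opens a node, the curvature tends to $-\infty$ and the angle around the divisor is zero. Thus the completion loses the curvature condition; indeed $\Mb$ is compact and simply connected. On planes that mix different parts of the surface, the curvature tends to zero. This asymptotic flatness was proved by Huang (\cite{Hu}) and analyzed further by Wolpert (\cite{W12}, \cite{W19}). It is the obstacle to repairing the first defect, since a small change of the metric can make an almost flat plane positively curved.

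In this paper we show that the repair can be made, within K\"ahler metrics, once the boundary is given a large orbifold order. Let $\bk$ assign a positive integer $k_\alpha$ to each $\Gamma$-orbit of essential simple closed curves $\alpha$. Let $\Mb[\bk]$ be the compact orbifold obtained from $\Mb$ by replacing the parameter $t_\alpha$ that opens a node with its $k_\alpha$-th root. Its fundamental group is $\Gamma/\Gamma[\bk]$, where $\Gamma[\bk]$ is generated by the $k_\alpha$-th powers of all Dehn twists (see \cite{EF}). Our main theorem is the following.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a $k_0=k_0(g,n,\varepsilon)$ with the following property. If all $k_\alpha\geq k_0$, then $\Mb[\bk]$ carries a smooth K\"ahler metric with nonpositive curvature operator, and hence nonpositive sectional curvature. On $\M$ the sectional curvature is negative, and the metric is the Weil-Petersson metric wherever the systole is at least $\varepsilon$.
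\end{theorem}

The number $k_0$ comes from a compactness argument, and we have no estimate for it. The proof does show exactly how much flatness remains. At a noded surface, the tangent space of $\Mb[\bk]$ is a direct sum of one line for each node and of the tangent spaces to the Teichm\"uller spaces of the components. Say that a node belongs to the components on which it lies. Call two summands, possibly equal, \emph{linked} if they belong to a common component.

\begin{theorem}\label{flat}
For the metric of Theorem \ref{main}, a real $(1,1)$-vector lies in the kernel of the curvature operator if and only if its component in each linked pair of summands is zero. In particular, the sectional curvature is pinched between two negative constants if and only if $d=2$.
\end{theorem}

The cases with $d=2$ are the twice-punctured torus and the five-times-punctured sphere. For these, Brock and Farb (\cite{BF}) asked whether the Weil-Petersson curvature stays away from zero, and Huang showed that it does not. His planes are spanned by two pinching directions. In our metric such a plane is flat exactly when the two nodes lie on no common component.

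Theorem \ref{main} has two kinds of consequences. The first concerns groups.

\begin{cor}\label{group}
If all $k_\alpha\geq k_0$, the universal cover of $\Mb[\bk]$ is a Stein manifold diffeomorphic to $\mathbb R^{2d}$. The group $\Gamma/\Gamma[\bk]$ is a CAT(0) group, and
\[
H^*(\Gamma/\Gamma[\bk];\mathbb Q)\cong H^*(\Mb;\mathbb Q).
\]
\end{cor}

For suitable powers, these groups were known to be virtually K\"ahler (\cite{AF}), acylindrically hyperbolic (\cite{DHS}) and hierarchically hyperbolic (\cite{BHMS}). None of these properties gives a CAT(0) space or the asphericity of $\Mb[\bk]$. Eyssidieux and Funar (\cite{EF}) left open two conjectures for these orbifolds: that of Shafarevich, that the universal cover is holomorphically convex, and that of Toledo, that the fundamental group has nonzero second Betti number. Corollary \ref{group} settles both for all large orders.

The second consequence concerns closed manifolds. Suitable orbifolds $\Mb[\bk]$ are finitely covered by smooth projective varieties (\cite{Lo}). By \cite[Theorem 1.1]{EF}, this is so whenever $\bk$ is an odd constant $k\geq5$ and $(g,n)\neq(2,0)$.

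\begin{cor}\label{manifold}
Let all $k_\alpha\geq k_0$, and let $N$ be a manifold that finitely covers $\Mb[\bk]$. Then $N$ is a closed K\"ahler manifold of nonpositive sectional curvature and rank one. Every compact K\"ahler manifold homotopy equivalent to $N$ is biholomorphic or conjugate biholomorphic to $N$. If $d\geq3$, then $N$ is not homotopy equivalent to a compact locally symmetric space.
\end{cor}

Compact K\"ahler manifolds of nonpositive curvature are scarce. The earlier constructions known to us start from a locally symmetric metric and branch it (\cite{MS}, \cite{Zh1}, \cite{Zh2}, \cite{De}, \cite{ST}). Closest to ours is the case $(g,n)=(0,5)$, which gives surfaces of Hirzebruch: the order $k=5$ yields a ball quotient, and Zheng found negatively curved K\"ahler metrics on surfaces of this type. Theorem \ref{main} is also an analogue of the cusp closing of Hummel and Schroeder (\cite{HS}), although their compactified surfaces carry no K\"ahler metric of nonpositive curvature (\cite{DC}).

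Our method is to keep the Weil-Petersson symplectic form and to move the complex structure, by changing the modulus of the collar of each short geodesic by an amount depending on its length. Near a noded surface, the resulting metric has the potential
\[
\Phi=\max_L\Big(\sum_e\big(V_e(L_e)+L_e\log|t_e|^2\big)+S(t,s,L)\Big).
\]
Here $e$ runs over the nodes, the functions $V_e$ are at our disposal, and $S$ is a fixed real analytic function that splits as a sum on every boundary stratum. The splitting shows that distant parts of the surface interact only along paths in the dual graph. The leading term of each path then has a definite sign, however small it is.

Several ideas come from earlier work. The surgery is a complex earthquake in the sense of McMullen (\cite{Mc1}), and its symplectic behavior is related to results of Kawai (\cite{Ka}) and Krasnov-Schlenker (\cite{KS}). McMullen (\cite{Mc2}) modified the Weil-Petersson metric by functions of the short lengths. The formula for $\Phi$ is modeled on the Liouville action (\cite{ZT}) and its factorization in the physics literature (\cite{ZZ}), and our choice of $V_e$ near zero is Guillemin's boundary condition for toric metrics (\cite{Gu}). Our path weights extend Wolpert's estimate for the decay of the Green's function across collars (\cite{W19}).

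Section 2 fixes notation and states the results we quote. Section 3 contains the proofs of Theorems \ref{main} and \ref{flat}. In $\S3.1$ we treat the model case of one cylinder and define the surgery; in $\S3.2$ we construct $S$; in $\S3.3$ we estimate the curvature of $\Phi$; in $\S3.4$ we show that the local metrics come from one global map; and in $\S3.5$ we extend the metric over the boundary. The corollaries are proved in Section 4.

\section{Notations and Background}

For a K\"ahler metric $\bg=(\Phi_{i\bar j})$ and a Hermitian matrix $\xi$, put
\begin{equation}\label{curv}
R_{i\bar jk\bar l}=\Phi_{i\bar jk\bar l}-\sum\bg^{\bar qp}\Phi_{ik\bar q}\Phi_{p\bar j\bar l},
\qquad
\N(\xi)=\sum R_{i\bar jk\bar l}\,\xi_{ij}\xi_{kl}.
\end{equation}
Up to a positive factor, $-\N$ is the curvature operator on real $(1,1)$-vectors, and the curvature operator vanishes on their orthogonal complement. The plane spanned by the real parts of two $(1,0)$-vectors $X,X'$ gives the nonzero tensor $\xi=\sqrt{-1}(X\otimes\bar X'-X'\otimes\bar X)$, and its curvature is a positive multiple of $-\N(\xi)$.

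Let $\pr:\Pj\to\T$ be the bundle of complex projective structures that differ from the Fuchsian structure $\sigma_F$ by a quadratic differential with at most simple poles at the punctures. We measure the difference of two structures by half the Schwarzian derivative, and regard it as a cotangent vector to $\T$. We scale the usual pairing by a universal real constant so that, in a family obtained by plumbing $zw=t$, the value of $q$ on $t\,\p/\p t$ is the constant Laurent coefficient of $q/(dz/z)^2$. A Bers section $\sigma_B$ is the holomorphic section of $\Pj$ given by the quasifuchsian groups with a fixed second surface.

We use five known facts. They hold for all hyperbolic surfaces of finite area.
\begin{itemize}
\item[(F1)] The form $\N$ of the Weil-Petersson metric is positive definite (\cite{LSY}, \cite{Wu}). Indeed, let $\nu_i$ be a basis of harmonic Beltrami differentials, let $\xi(z,z')=\sum\xi_{ij}\nu_i(z)\overline{\nu_j(z')}$, and let $G>0$ be the kernel of the positive operator $-2(\Delta-2)^{-1}$. The Tromba-Wolpert formula (\cite{Tr}, \cite{W86}) reads
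\[
\N(\xi)=\iint G(z,z')\big(\xi(z,z)\xi(z',z')+|\xi(z,z')|^2\big)\,dA\,dA'.
\]
\item[(F2)] In Fenchel-Nielsen coordinates, $\wWP=\frac12\sum d\ell\wedge d\tau$ (\cite{W85}).
\item[(F3)] For disjoint simple closed geodesics $\alpha\neq\beta$,
\[
\langle\operatorname{grad}\ell_\alpha,\operatorname{grad}\ell_\beta\rangle_{WP}
=\frac2\pi\sum\Big(u\log\frac{u+1}{u-1}-2\Big),
\]
where $u$ runs over the hyperbolic cosines of the lengths of their common perpendiculars (\cite{Ri}). Each term in parentheses is at least $\frac23u^{-2}$.
\item[(F4)] At a cusp, let $Z$ be a coordinate in which the metric is $|dZ|/(|Z|\log|Z|^{-1})$, and let $z$ be a coordinate depending holomorphically on the surface. Then $\log|\frac{dZ}{dz}(0)|^2$ is strictly plurisubharmonic on Teichm\"uller space. Its Levi form is a positive multiple of the Takhtajan-Zograf metric of the cusp (\cite{W07}).
\item[(F5)] $d(\sigma_F-\sigma_B)=\sqrt{-1}\,c_1\wWP$ for a universal real constant $c_1\neq0$ (\cite{Mc2}).
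\end{itemize}

For a local holomorphic section $\sigma$ of $\Pj$, let $\vartheta_\sigma$ be the holomorphic $1$-form on $\Pj$ whose value at $p$ is the pullback of the covector $p-\sigma(\pr p)$. Put $\Omega=d\vartheta_{\sigma_B}$. Then
\begin{equation}\label{Omega}
\sigma_F^*\Omega=\sqrt{-1}\,c_1\wWP,\qquad \Omega=d\vartheta_\sigma+\pr^*\beta_\sigma,
\end{equation}
where $\beta_\sigma=d(\sigma-\sigma_B)$ is a closed holomorphic $2$-form. By (F5), $\beta_\sigma=0$ when $\sigma$ is another Bers section. So $\Omega$ is $\Gamma$-invariant.

Now let $X_0$ be a marked surface with nodes. Its dual graph has a vertex $v$ for each component $X_v$ of the complement of the nodes, and a set $E$ of $m\geq1$ edges, one for each node. Let $s_v$ be holomorphic coordinates on the Teichm\"uller space of $X_v$, centered at $X_v$. Give the nearby surfaces the Bers section that is Fuchsian at $s_v=0$. At each puncture coming from a node, exponentiating the developing map gives a coordinate $z$, holomorphic in $s_v$, such that $\log z$ is a projective chart. We scale these coordinates so that the discs $|z|\leq2$ lie deep in the cusps.

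If $z,w$ are the two coordinates at the node $e$, we plumb by $zw=t_e$. This gives a universal deformation $X_{t,s}$ of $X_0$ over a polydisc $U$. The polydisc is the quotient of a neighborhood of $X_0$ in the augmented Teichm\"uller space by the Dehn twists about $E$ (\cite{ACG}, \cite{HK}).

Since $\log z+\log w=\log t_e$, the projective structures glue to a holomorphic section $\sigma_0$. The projective structures $\sigma_0+q$ extend to a vector bundle $\Pb\to U$ of rank $d$. In the neck $e$,
\begin{equation}\label{neck}
q=Q_e(z,w)\Big(\frac{dz}z\Big)^2,\qquad Q_e=q_0+\sum_{j>0}(q_jz^j+q_j'w^j),
\end{equation}
with coefficients holomorphic on $\Pb$. Over $t_e=0$ this means that $q$ may have double poles at the node, with equal leading coefficients on the two sides. We write $p_0\in\Pb$ for the point $t=s=q=0$, which is the Fuchsian structure of $X_0$.

Finally, $A\asymp B$ means that $A/B$ lies between two positive constants.

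\section{K\"ahler Metrics of Nonpositive Curvature}

This section proves the main theorem, which we recall in short form.

\begin{thm1}
If all $k_\alpha$ are large, then $\Mb[\bk]$ carries a smooth K\"ahler metric with $\N\geq0$. On $\M$ the form $\N$ is positive definite, and on a prescribed thick part the metric is the Weil-Petersson metric.
\end{thm1}

\subsection{Surgery on Cylinders}

We begin with the model case. Let $V$ be a concave function and put $\eta=-1/V''$. On a punctured disc, the potential $\max_L(V(L)+L\log|t|^2)$ defines the metric $\eta(L)|dt/t|^2$, whose curvature is $-2\eta''$. The choice
\[
V^0(L)=2\pi\sqrt L,\qquad \eta^0(L)=\tfrac2\pi L^{3/2}
\]
gives the Weil-Petersson cusp. A function $\eta$ that is smooth at $0$, with $\eta(0)=0$ and $\eta'(0)=1/k$, gives an orbifold point of order $k$.

For $0<\delta\leq\frac15$, a \emph{$\delta$-profile} is a smooth positive function $\eta$ on $(0,\infty)$ such that
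\[
\eta(0+)=0,\qquad \eta''\geq1\ \text{ on }(0,\tfrac15],\qquad \eta=\eta^0\ \text{ on }[\delta,\infty).
\]
It determines $V$ by $V''=-1/\eta$ and $V=V^0$ on $[\delta,\infty)$. The profile has \emph{order $k$} if it is smooth up to $0$ and $\eta'(0)=1/k$. Note that $\eta^0$ is a $\delta$-profile for every $\delta$.

\begin{lem}\label{profile}
For each $\delta$ there are $\delta$-profiles of every sufficiently large order. If $\eta$ is any $\delta$-profile and $\epsilon=\max(L,\delta)\leq\frac15$, then
\[
\tfrac12L^2\leq\eta(L)\leq L\eta'(L),\qquad \eta'(L)\leq\sqrt\epsilon,\qquad
V'(L)\geq\frac{\log(1/L)}{\sqrt\epsilon\,\log(1/\epsilon)}.
\]
\end{lem}

\begin{proof}
Put $\eta(L)=L/k+\int_0^L(L-x)u(x)\,dx$, where $u=(\eta^0)''$ near $\delta$ and beyond. The condition $\eta=\eta^0$ on $[\delta,\infty)$ prescribes two moments of $u$ on $[0,\delta]$. It holds for $1/k=0$ and $u=(\eta^0)''$, which is integrable and greater than $1.06$ on $(0,\frac15]$. Truncate this function smoothly very near $0$. For large $k$ the two moments can then be corrected by small multiples of two fixed bump functions, keeping $u\geq1$.

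The first three inequalities follow from convexity and $\eta'(\epsilon)=\frac3\pi\sqrt\epsilon$. They give
\[
V'(L)=\frac\pi{\sqrt\epsilon}+\int_L^\epsilon\frac{dx}{\eta(x)}\geq\frac{1+\log(\epsilon/L)}{\sqrt\epsilon},
\]
which implies the last one because $\log(1/\epsilon)\geq1$.
\end{proof}

Let $\alpha$ be a short geodesic of length $\ell_\alpha$ on a hyperbolic surface $Y\in\T$. Put
\[
\lambda=\frac{\ell_\alpha}{4\pi},\qquad L_\alpha=\lambda^2.
\]
The annular cover belonging to $\alpha$ is $\{ZW=T^0:\ |Z|,|W|<1\}$, where
\[
\log|T^0|^{-2}=\pi/\lambda=(V^0)'(L_\alpha).
\]
The function $Z^{2\sqrt{-1}\lambda}$ develops it onto a half plane bounded by $\mathbb R$. By the collar lemma there is a universal $c_0>0$ such that the annuli $\{|Z|,|W|<c_0\}$ of the short geodesics embed disjointly in $Y$.

Let $T_\alpha=T^0e^{\zeta_\alpha}$, where $\zeta_\alpha\in\mathbb C$ and $|T_\alpha|<c_0^2$. Remove the collar and insert $\{ZW=T_\alpha:\ |Z|,|W|<c_0\}$, attached by $Z$ at one end and by $W$ at the other. The chart $Z^{2\sqrt{-1}\lambda}$ extends the Fuchsian structure over the new annulus, because $W^{2\sqrt{-1}\lambda}$ is a M\"obius function of it.

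Doing this along a system of short geodesics gives a projective structure $P(Y,\zeta)\in\Pj$, marked by continuity from $\zeta=0$. It is smooth in $(Y,\zeta)$ and holomorphic in $\zeta$, since the M\"obius gluing maps are.

\begin{lem}\label{surgery}
There is a real constant $c_2$ such that
\[
P^*\Omega=\sqrt{-1}\,c_1\wWP+c_2\sum_\alpha dL_\alpha\wedge d\zeta_\alpha .
\]
\end{lem}

\begin{proof}
For $\zeta=\sqrt{-1}\,\theta$ with $\theta$ real, $P(Y,\zeta)$ is the Fuchsian structure of the surface obtained from $Y$ by twists of length $\theta_\alpha\ell_\alpha/2\pi$. On this locus the formula follows from (\ref{Omega}) and (F2). Neither side involves $d\bar\zeta$, and the coefficients of both are holomorphic in $\zeta$, which ranges over a product of half planes. So they agree everywhere.
\end{proof}

\subsection{The Local Potential}

Fix $X_0$ and its deformation as in Section 2. We shrink neighborhoods of $p_0$ without further mention. First we put the necks in normal form.

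\begin{lem}\label{normal}
Near $p_0$ there are a function $L_e=\lambda^2$ on $\Pb$ and a function $h_e(z,w)$ on the unit bidisc, both holomorphic in all variables and zero at $p_0$, with the following properties.
\begin{itemize}
\item With $\psi=\log z+h_e$, the function $\tan(\lambda\psi)/\lambda$ is a projective chart on the neck $e$. The same holds for $\psi'=\log w-h_e$. Also $h_e(0,0)=0$.
\item Where $t_e=0$, we have $L_e=Q_e(0,0)$, and $h_e(z,0)$ and $h_e(0,w)$ are determined by $Q_e(z,0)$ and $Q_e(0,w)$ respectively.
\end{itemize}
\end{lem}

\begin{proof}
On $zw=t_e$, differentiation in $\log z$ is the operator $D=z\p_z-w\p_w$. The Schwarzian of $\tan(\lambda\psi)/\lambda$ with respect to $\psi$ is $2\lambda^2$. By the chain rule, we must solve
\[
Q_e=L\,(1+Dh)^2+\frac12\,\frac{D^3h}{1+Dh}-\frac34\Big(\frac{D^2h}{1+Dh}\Big)^2 .
\]
Let $\mathcal B$ be the Banach algebra of power series in $z,w$ with summable coefficients. We look for $L\in\mathcal B$ that is a series in $zw$, and for $h$ that has no terms $(zw)^j$ and satisfies $D^3h\in\mathcal B$. The right side is a holomorphic function of $(L,h)$. Its derivative at zero is $(L,h)\mapsto L+\frac12D^3h$, an isomorphism onto $\mathcal B$. Apply the inverse function theorem, and let $L_e$ be the value of $L$ at $zw=t_e$. For the second assertion, restrict the equation to the origin and to the two axes, and use uniqueness.
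\end{proof}

Choose closed curves $\gamma_1,\dots,\gamma_{2(d-m)}$ in the components $X_v$ whose lengths are local coordinates on the product of their Teichm\"uller spaces. The squared traces $F_j$ of their holonomies are holomorphic on $\Pb$. Define
\[
\Rl=\{p\in\Pb\text{ near }p_0:\ \text{all }F_j(p)\text{ and all }L_e(p)\text{ are real}\}.
\]

\begin{lem}\label{coords}
$\Rl$ is a real analytic manifold with coordinates $(t,s,L)\in\mathbb C^d\times\mathbb R^m$.
\end{lem}

\begin{proof}
We show that $(t,s,L,\im F)$, with $L$ complex, are coordinates on $\Pb$ at $p_0$. The dimensions agree. A vector in the kernel of the differential is a quadratic differential $q$ on $X_0$ with no double poles. On each $X_v$, the structures $\sigma_F+\epsilon q$ are quasifuchsian. Their first surface is $X_v$, and their second surface is the mirror image of some $Y(\epsilon)$. By Bers' embedding theorem, $\dot Y=0$ only if $q=0$ on $X_v$.

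The function $F_j$ is holomorphic in the first surface and antiholomorphic in $Y$. Its derivative along our path is therefore $\bar\p F_j(\dot Y)$, computed on Teichm\"uller space, with imaginary part $\pm\frac12dF_j(J\dot Y)$. If all these vanish, then $\dot Y=0$.
\end{proof}

Next we locate the ends of each neck. Suppose the coordinate $z$ of the node $e$ lies on $X_v$. Fix a loop in $X_v$, based at $z=\frac12$, whose holonomy at $p_0$ is hyperbolic. In the chart $\tan(\lambda\psi)/\lambda$, its attracting fixed point is a holomorphic function on $\Pb$. It is finite, because at $p_0$ the point $\infty$ is a parabolic fixed point. Write it as $-\tan(\lambda a)/\lambda$, with $a$ holomorphic near $p_0$. Define $a'$ in the same way from $w$ and $\psi'$, and put
\[
b_e=2\re(a+a').
\]

\begin{lem}\label{recognize}
Let $p=P(Y,\zeta)$ be obtained by surgery along $E$. If $Y\to X_0$ and all $T_e\to0$, then $p\to p_0$. For $Y$ close to $X_0$ and all $T_e$ small, $p$ lies in $\Rl$, and
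\begin{equation}\label{dictionary}
L_e(p)=\Big(\frac{\ell_e(Y)}{4\pi}\Big)^2,\qquad \log|T_e|^2=\log|t_e|^2+b_e(p).
\end{equation}
\end{lem}

\begin{proof}
We argue along a sequence. There are embeddings into $Y$ of compact subsurfaces exhausting $\bigsqcup X_v$, compatible with the markings, under which the hyperbolic metrics converge smoothly. As $T_e\to0$, a slower exhaustion survives the surgery. So $\pr(p)\to X_0$ as well.

Compare these embeddings with the ones supplied by plumbing. Both are asymptotically conformal. Any limit of the comparison maps is a conformal automorphism of $X_v$ homotopic to the identity, and so is the identity. Thus, in the plumbing coordinates, the metric inherited from $Y$ converges on compact sets to the complete hyperbolic metric of $X_0$. It follows that $p\to p_0$. It also follows that the circles $|z|=\frac12$ and $|w|=\frac12$ lie in the new collar, and that $\log|Z|$ and $\log|W|$ are bounded on them, respectively.

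The holonomy of each $X_v$ is the same as in $Y$, so the $F_j$ are real. The holonomy around the neck gives $\cosh^2(2\pi\sqrt{L_e})=\cosh^2(\ell_e/2)$. Since $L_e$ and $\ell_e$ are small, this proves the first equation, and $p\in\Rl$.

The charts $Z^{2\sqrt{-1}\lambda}$ and $e^{2\sqrt{-1}\lambda\psi}$ have the same multiplier $e^{-\ell_e}\neq1$ around the neck, so they are proportional. Hence $\log Z=\psi+a^*$ for a constant $a^*$ with bounded real part. In the first chart, the fixed point that defines $a$ is $e^{2\sqrt{-1}\lambda(a^*-a)}$, and it is real. So $2\lambda\re(a^*-a)\in\pi\mathbb Z$. As $\lambda\to0$, this forces $\re a^*=\re a$. Therefore $\log|Z|=\re(\psi+a)$, and likewise $\log|W|=\re(\psi'+a')$. Adding these gives the second equation.
\end{proof}

For $E'\subset E$, we call the components $K$ of the dual graph with $E'$ removed the \emph{pieces}. The \emph{inner variables} of $K$ are the $s_v$ with $v\in K$, and the $t_e,L_e$ with $e\notin E'$ an edge of $K$. The \emph{variables} of $K$ are the inner ones together with the $L_e$ for which $e\in E'$ has an endpoint in $K$. On $\Rl$, the operator $\p$ acts on $(t,s)$ only.

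\begin{pro}\label{generating}
There is a real analytic function $S(t,s,L)$, defined on a full neighborhood of the origin, such that:
\begin{itemize}
\item[(a)] $\p S/\p L_e=b_e$, and $\Omega=d\,\p\big(\sum L_e\log|t_e|^2+S\big)$ on the part of $\Rl$ where all $t_e\neq0$;
\item[(b)] for every $E'\subset E$, the restriction of $S$ to $\{t_e=0:\ e\in E'\}$ is a sum $\sum_KS_K$, where $S_K$ depends only on the variables of the piece $K$;
\item[(c)] $\sqrt{-1}\,\p\bar\p S(0,s,0)$ is $c_1$ times the sum of the Weil-Petersson forms of the components.
\end{itemize}
\end{pro}

\begin{proof}
The coefficient of $dt_e/t_e$ in $\vartheta_{\sigma_0}$ is $Q_e(0,0)$, which equals $L_e$ on $t_e=0$. The coefficients of $ds_v$ are integrals of $q$ against Beltrami differentials on $X_v$ supported outside the discs. Hence
\[
\vartheta_{\sigma_0}=\sum L_e\frac{dt_e}{t_e}+\vartheta',
\]
where $\vartheta'$ is a combination of the $dt_e$ and $ds$ with coefficients holomorphic on $\Pb$. Let $\beta=\beta_{\sigma_0}$. It is defined on $U\cap\{\prod t_e\neq0\}$, since $\Omega$ is $\Gamma$-invariant.

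The pairs $(Y,\zeta)$ of Lemma \ref{recognize} with $\zeta$ real form a manifold of dimension $2d+m$, which $P$ maps into $\Rl$. By (\ref{dictionary}), $\zeta$ is a smooth function of $P(Y,\zeta)$, and $\pr P(Y,0)=Y$. So $P$ is a local diffeomorphism to $\Rl$ along $\zeta=0$. Since $|T^0|$ is a function of $L_e$, Lemma \ref{surgery} gives
\[
2\re\Omega=c_2\sum dL_e\wedge d(\log|t_e|^2+b_e)
\]
on an open subset of $\Rl$. By real analyticity this holds on the connected set where all $t_e\neq0$. With (\ref{Omega}) it becomes
\[
2\re\beta=(c_2-1)\sum dL_e\wedge d\log|t_e|^2+c_2\sum dL_e\wedge db_e-2\re d\vartheta' .
\]
The left side has no $dL_e$ components, and the last two terms are bounded. Thus $c_2=1$. Then $\beta$ is bounded, so it extends holomorphically to $U$. The radial homotopy formula gives $\beta=d\beta_1$, where $\beta_1$ is holomorphic and vanishes on the radial vector field. The identity above now says that the real analytic form
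\[
\varphi=2\re(\vartheta'+\beta_1)+\sum b_e\,dL_e
\]
is closed. Let $S$ be its integral along rays from the origin. This proves (a). Note that $\beta_1$ contributes nothing to the integral.

Suppose $t_e=0$ for $e\in E'$. Then $q$ is a collection of differentials, one on the surface of each piece. The only constraint is that the two leading coefficients at $e\in E'$ both equal $L_e$. Each $F_j$, and each $L_e$ with $e\notin E'$, involves one piece. The argument of Lemma \ref{coords} applies to each piece separately. It shows that on $\Rl$ the restriction of $q$ to the piece $K$ depends only on the variables of $K$. This restriction determines the coefficients of $\vartheta'$ along the inner variables of $K$. By Lemma \ref{normal}, it also determines $a$ or $a'$ at each end of an edge that lies in $K$. So $\varphi-2\re\beta_1$ restricts to a sum of forms, each in the variables of one piece. Radial integration gives (b).

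Where $t=0$ and $L=0$, the Fuchsian structures of the components satisfy the equations of $\Rl$. Hence $\vartheta'=\sum_v(\sigma_F-\sigma_B)$ there, and (c) follows from (F5).
\end{proof}

Now choose a $\delta$-profile $\eta_e$ for each $e\in E$. Where all $t_e\neq0$, use the coordinates $x=(y,s)$ with $y_e=\log t_e$, and put
\begin{equation}\label{A}
A(x,L)=\sum_e\big(V_e(L_e)+L_e(y_e+\bar y_e)\big)+S(t,s,L).
\end{equation}
Fix a small $L_*>0$, and let $\delta<L_*$. Then $A$ is strictly concave in $L\in(0,L_*]^m$, because $V_e''\leq-1/\eta^0(L_*)$. The derivative $A_{L_e}$ tends to $+\infty$ as $L_e\to0$, and it is negative at $L_e=L_*$ if $t$ is small. So $A$ has a unique critical point $L(x)$, a maximum, determined by
\begin{equation}\label{critical}
V_e'(L_e)+\log|t_e|^2+S_{L_e}=0 .
\end{equation}
The neighborhood on which this holds does not depend on the profiles. Define
\[
\Phi(x)=A(x,L(x)),\qquad \sigma_\eta(x)=(x,L(x))\in\Rl,\qquad H=(-A_{LL})^{-1}.
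\]
At the critical point $\p\Phi=\p A$, so Proposition \ref{generating}(a) gives
\begin{equation}\label{section}
\sigma_\eta^*\Omega=-\p\bar\p\Phi .
\end{equation}

From here to the end of $\S3.3$, all limits and all symbols $o$, $O$, $\asymp$ refer to $\delta\to0$ and $(t,s)\to0$ with all $t_e\neq0$. They are uniform in the profiles and in the relative sizes of the $t_e$. Functions of $L$ are evaluated at $L(x)$. By (\ref{critical}) we have $L_e\to0$, and Lemma \ref{profile} gives
\begin{equation}\label{small}
\eta_e,\ \eta_e'\to0,\qquad \rho_e:=\frac{\eta_e'}{\eta_e}\to\infty,\qquad |t_e|=o(\eta_e^{\,j})\ \text{ for every }j .
\end{equation}
Since $H^{-1}=\operatorname{diag}(1/\eta_e)-S_{LL}$, we also have
\begin{equation}\label{Hrough}
H_{ef}=\eta_e\delta_{ef}+\eta_e\eta_f\big(S_{L_eL_f}(0)+o(1)\big).
\end{equation}
The Hermitian form $\bg=\Phi_{x\bar x}$ equals $S_{x\bar x}+\sum H_{ef}A_{L_ex}A_{L_f\bar x}$. A derivative of $S$ in $y_e$ is $O(|t_e|)$. Therefore
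\begin{equation}\label{metric}
\bg=\sum\eta_e|dy_e|^2+\sum S_{s_i\bar s_j}(0)\,ds_i\,d\bar s_j+o\Big(\sum\eta_e|dy_e|^2+|ds|^2\Big).
\end{equation}

The next lemma contains all the signs we need.

\begin{lem}\label{signs}
\begin{itemize}
\item[(a)] $c_1>0$. Hence $S_{s\bar s}(0)$ and $\bg$ are positive definite.
\item[(b)] If $v$ is an endpoint of $e$, the matrix $S_{L_es_v\bar s_v}(0)$ is positive definite.
\item[(c)] If $e\neq f$ have a common endpoint, then $S_{L_eL_f}(0)>0$.
\end{itemize}
\end{lem}

\begin{proof}
The constant $c_1$ and the function $S$ do not depend on the profiles, so we may take all $\eta_e=\eta^0$. By Lemma \ref{recognize} with $\zeta=0$, the Fuchsian structure solves (\ref{critical}). Thus $\sigma_\eta=\sigma_F$, and $\sqrt{-1}\,\p\bar\p\Phi=c_1\wWP$. Since $\Phi_{y_e\bar y_e}>0$ by (\ref{metric}), we get $c_1>0$. The rest of (a) follows from Proposition \ref{generating}(c) and (\ref{metric}).

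Where $t=0$ and $L=0$, the chart of Lemma \ref{normal} is $\psi$ itself, and the circle at infinity is the line $\re\psi=-\re a$. So $e^{\psi+a}$ is the coordinate $Z$ of (F4), and $2\re a=\log|\frac{dZ}{dz}(0)|^2$. The same holds for $a'$. As $S_{L_e}=2\re(a+a')$, (b) follows from (F4).

For (c), take $s=0$ and let all $t_e$ equal one number $t\to0$. All the short lengths are then comparable to one number $\ell$, and $\eta_e\asymp\ell^3$. From $\Phi_{y_f}=L_f+t_fS_{t_f}$ we see that $\bar\p L_f=\bg(\p_{y_f},\cdot)+O(|t|)$. Differentiating (\ref{critical}) gives $\p L_e/\p y_f=H_{ef}+O(|t|)$. With (\ref{Hrough}) and (\ref{metric}), this yields
\[
\bg^{-1}(\p L_e,\bar\p L_f)=H_{ef}+O(|t|\ell^{-3})=\eta_e\eta_f\big(S_{L_eL_f}(0)+o(1)\big).
\]
The real part of the left side is a fixed positive multiple of $\ell_e\ell_f\langle\operatorname{grad}\ell_e,\operatorname{grad}\ell_f\rangle_{WP}$. The two collars adjoin the same thick part, so the two geodesics are at distance at most $2\log(1/\ell)+O(1)$. By (F3) the real part is at least a positive constant times $\ell^6\asymp\eta_e\eta_f$.
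\end{proof}

\subsection{Curvature in the Almost Flat Directions}

We call the vertices and the edges of the dual graph \emph{sites}. A path is a sequence of sites in which consecutive terms are an edge and one of its endpoints. For sites $p\neq q$ put
\[
\kappa(p,q)=\max\prod\eta_e,
\]
where the maximum is over paths from $p$ to $q$, and the product is over the edges of the path other than its first and last terms. Put $\kappa(p,p)=1$. Then $\kappa\leq1$, and joining two paths gives
\begin{equation}\label{triangle}
\kappa(p,e)\,\eta_e\,\kappa(e,q)\leq\kappa(p,q).
\end{equation}

Write $A^{(j)}$ for the $j$-th derivative of $A$ in the variables $(x,\bar x,L)$, as a complex multilinear form. Let $\mathbb W$ be the complex span of the $\p_y,\p_s,\p_L$, and let $\overline{\mathbb W}$ be that of the $\p_{\bar y},\p_{\bar s},\p_L$. Let $M$ be the restriction of $A^{(2)}$ to $\mathbb W\times\overline{\mathbb W}$. Lifting to the graph of $L(x)$ identifies the $(1,0)$-vectors with the $X\in\mathbb W$ such that $M(X,\p_{L_e})=0$ for all $e$. Explicitly,
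\begin{equation}\label{lift}
X^{y_e}-\eta_e^{-1}X^{L_e}+S^{(2)}(X,\p_{L_e})=0 .
\end{equation}
These equations determine the $y$-components from the others. So there is a frame $X_i$ of lifts dual to the $dL_e$ and $ds_j$. An index $i$ is either an edge or one of the coordinates of some $s_v$, and its site is that edge or the vertex $v$. We evaluate $\kappa$ on indices through their sites, and we put $\rho_i=1$ if $i$ is not an edge.

\begin{pro}\label{estimate}
For Hermitian tensors $\xi=\sum\xi_{ij}X_i\otimes\bar X_j$, the metric $\bg$ satisfies
\[
\N(\xi)\asymp\F(\xi):=\sum_e\frac{\eta_e''}{\eta_e^2}\,\xi_{ee}^2+\sum_{i,j}\rho_i\rho_j\,\kappa(i,j)\,|\xi_{ij}|^2 .
\]
In particular $\N$ is positive definite when $\delta$ and $(t,s)$ are small.
\end{pro}

The proof needs three lemmas. Put $B_e=A^{(3)}(\p_{L_e},\cdot,\cdot)$ and $B_{eij}=B_e(X_i,\bar X_j)$. For covectors $\phi$ on $\overline{\mathbb W}$ and $\phi'$ on $\mathbb W$, define $M^{-1}(\phi,\phi')=\phi'(X)$, where $M(X,\cdot)=\phi$.

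\begin{lem}\label{formula}
In the frame $X_i$,
\[
R_{i\bar jk\bar l}=\sum_{e,f}H_{ef}\big(B_{eij}B_{fkl}+B_{eil}B_{fkj}\big)+\Theta_{ijkl},
\]
where $\Theta_{ijkl}=A^{(4)}(X_i,\bar X_j,X_k,\bar X_l)-M^{-1}(\phi,\phi')$, with $\phi=A^{(3)}(X_i,X_k,\cdot)$ and $\phi'=A^{(3)}(\cdot,\bar X_j,\bar X_l)$.
\end{lem}

\begin{proof}
Center the coordinates at the given point, and subtract from $L$ the linear part of $L(x)$. The coordinate directions of $x$ then become their lifts, and
\[
A=A(x,0)+\tfrac12\sum L_eB_e(x,x)-\tfrac12\sum(H^{-1})_{ef}L_eL_f+O\big(|x|^3|L|+|x||L|^2+|L|^3\big).
\]
Maximizing in $L$ gives
\[
\Phi=A(x,0)+\tfrac18\sum H_{ef}B_e(x,x)B_f(x,x)+O(|x|^5).
\]
So the second and third derivatives of $\Phi$ are those of $A$. The fourth has one extra term $\sum H_{ef}B_eB_f$ for each of the three pairings of its arguments. Two of these appear in the statement. The third is $\sum H_{ef}\phi(\p_{L_e})\phi'(\p_{L_f})$.

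The splitting of $\mathbb W$ into the lifts and the span of the $\p_{L_e}$ is orthogonal for $M$, and $M=\bg\oplus(-H^{-1})$. Hence this third term and the quadratic term of (\ref{curv}) add up to $-M^{-1}(\phi,\phi')$.
\end{proof}

Let $B'$ be $B$ with $V_e'''$ subtracted from each entry $B_{eee}$. Let $\Theta'$ be $\Theta$ with $V_e''''$ subtracted from each entry $\Theta_{eeee}$.

\begin{lem}\label{decay}
Each of $S_{L_eL_f}$, $B'_{eij}$ and $\Theta'_{ijkl}$ is $O(\kappa_*^3)$, where $\kappa_*$ is the least value of $\kappa$ on a pair of its indices. If $i,j,k,l$ all have the same vertex $v$ as their site, then $B'_{eij}\to S_{L_es_i\bar s_j}(0)$, and $\Theta'_{ijkl}$ tends to the curvature tensor of $S(0,s,0)$ at $s=0$.
\end{lem}

\begin{proof}
We use decoupling parameters, as in a cluster expansion. Extend $S$ to a holomorphic function of the independent variables $(t,\bar t,s,\bar s,L)$. For $r\in\mathbb C^m$ with $|r_e|\leq\eta_e^{-3}$, replace $t_e$ and $\bar t_e$ in $S$ by $r_et_e$ and $r_e\bar t_e$. Keep the point $(x,L)$ fixed. Define $M$, $X_i$, $\bar X_j$, $B'$ and $\Theta'$ by the same formulas as before, with $\bar X_j$ determined by the analogue of (\ref{lift}) in $\overline{\mathbb W}$. The original quantities are the values at $r=(1,\dots,1)$.

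\emph{Step 1: the three quantities are bounded holomorphic functions of $r$.} Call a vector \emph{moderate} if its $y_e$- and $\bar y_e$-components are $O(\eta_e^{-2})$ and its other components are $O(1)$. A derivative of $S$ has a factor $O(|r_et_e|)$ for each edge $e$ whose variable $y_e$ or $\bar y_e$ occurs in it. By (\ref{small}), the derivatives of $S$ of order at most four are bounded on moderate vectors, and the $y$- and $\bar y$-components contribute $o(1)$ to them.

By (\ref{lift}), $X_i^{y_e}=\eta_e^{-1}\delta_{ie}+O(1)$. So the $X_i$, and likewise the $\bar X_j$, are moderate. This bounds $S_{L_eL_f}$, $B'$, and the contribution of $A^{(4)}$ to $\Theta'$.

Take the moderate basis $\p_{y_e}$, $\p_{L_e}+\frac1{2\eta_e}\p_{y_e}$, $\p_{s_j}$ of $\mathbb W$, and the conjugate basis of $\overline{\mathbb W}$. In these bases the terms $V_e''$ cancel, and
\begin{equation}\label{block}
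M\longrightarrow
\begin{pmatrix}0&I&0\\ I&S_{LL}(0)&S_{L\bar s}(0)\\ 0&S_{sL}(0)&S_{s\bar s}(0)\end{pmatrix}.
\end{equation}
The limit is invertible, so $M^{-1}$ is bounded in these bases.

The only unbounded part of $\phi$ is $V_e'''dL_e$, which occurs when $i=k=e$. In that case put $\Xi=V_e'''\p_{y_e}$, and otherwise put $\Xi=0$. This vector is moderate, since $V'''=\eta'/\eta^2$. Define $\Xi'\in\overline{\mathbb W}$ from $j,l$ in the same way. Then
\[
M^{-1}(\phi,\phi')=M^{-1}\big(\phi-M(\Xi,\cdot),\ \phi'-M(\cdot,\Xi')\big)+\phi'(\Xi)+\phi(\Xi')-M(\Xi,\Xi').
\]
We have $M(\p_{y_e},\cdot)=dL_e+S^{(2)}(\p_{y_e},\cdot)$. So the two covectors and the three numbers on the right involve only derivatives of $S$ on moderate vectors. Hence $\Theta'$ is bounded.

If $i,j,k,l$ have the site $v$, then $\phi(\p_{\bar y_e})$ and $\phi'(\p_{y_e})$ tend to zero. By (\ref{block}), the limit of $M^{-1}(\phi,\phi')$ is the contraction of their $s$-components with $S_{s\bar s}(0)^{-1}$. This gives the stated limit of $\Theta'$. The limit of $B'$ is immediate.

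\emph{Step 2: vanishing.} Suppose $r_e=0$ for all $e\in E'$. Then $S=\sum S_K$ by Proposition \ref{generating}(b). By the sites of a piece $K$ we mean its vertices and all edges with an endpoint in it. We claim that each of the three quantities vanishes unless all its indices have their sites in one piece.

If the site of $i$ is not a site of $K$, then $X_i$ has no component along any variable of $K$. This is clear for the $L$- and $s$-components. For the $y$-components it follows from (\ref{lift}), applied to the inner edges of $K$. The same holds for $\bar X_j$. This proves the claim for $S_{L_eL_f}$, for $B'$, and for the contribution of $A^{(4)}$.

For $e\in E'$ we have $\phi(\p_{\bar y_e})=\phi'(\p_{y_e})=0$. So the solution of $M(X,\cdot)=\phi$ has $X^{L_e}=0$, and its component $X^{y_e}$ does not affect $\phi'(X)$. The equations for the inner variables of the different pieces then separate, and
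\[
M^{-1}(\phi,\phi')=\sum_KM_K^{-1}(\phi_K,\phi_K').
\]
Here the subscript denotes restriction to the inner variables of $K$, and $M_K$ is invertible for the same reason as $M$. The covector $\phi_K$ vanishes unless $i$ and $k$ have their sites in $K$. The covector $\phi_K'$ vanishes unless $j$ and $l$ do. This proves the claim.

\emph{Step 3: Cauchy's estimate.} Expand one of the quantities in a power series in $r$, and let $p,q$ be the sites of two of its indices. Suppose the monomial $\prod r_e^{n_e}$ occurs. By Step 2 with $E'=\{e:n_e=0\}$, there is a path from $p$ to $q$ with $n_e>0$ on all its intermediate edges. By Step 1, the coefficient of the monomial is $O(\prod\eta_e^{3n_e})$. Summing over all such monomials gives $O(\kappa(p,q)^3)$ at $r=(1,\dots,1)$.
\end{proof}

\begin{lem}\label{green}
For $e\neq f$, the entry $H_{ef}$ is positive and $H_{ef}\asymp\eta_e\eta_f\,\kappa(e,f)$.
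\end{lem}

\begin{proof}
Put $\tilde\eta_e=(\eta_e^{-1}-S_{L_eL_e})^{-1}\asymp\eta_e$. The Neumann series is
\[
H_{ef}=\sum\tilde\eta_{e_0}S_{L_{e_0}L_{e_1}}\tilde\eta_{e_1}\cdots S_{L_{e_{j-1}}L_{e_j}}\tilde\eta_{e_j},
\]
summed over the sequences $e=e_0,\dots,e_j=f$ in which consecutive terms differ. Write $w=\eta_e\eta_f\kappa(e,f)$. By Lemma \ref{decay} and (\ref{triangle}), a sequence without repetition contributes $O(w)$.

Erasing loops from any other sequence with $j$ steps removes at least $\max(1,j-m)$ steps, each carrying a factor $O(\max\eta_e)$. There are at most $m^j$ sequences with $j$ steps. So all sequences with repetition together contribute $o(w)$.

Consider a sequence without repetition in which two consecutive edges have no common endpoint. For that pair $\kappa\to0$, and so $\kappa^3=o(\kappa)$. This sequence also contributes $o(w)$. All remaining terms are positive by Lemma \ref{signs}(c), and a path that realizes $\kappa(e,f)$ gives a term comparable to $w$.
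\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
From $V''=-1/\eta$ we obtain
\begin{equation}\label{cancel}
\eta_eV_e'''=\rho_e,\qquad V_e''''+2\eta_e(V_e''')^2=\eta_e''/\eta_e^2 .
\end{equation}
Since $\kappa\leq1$, $\eta_e'\to0$ and $\eta_e''\geq1$, we have
\begin{equation}\label{basic}
\kappa(i,j)|\xi_{ij}|\leq(\rho_i\rho_j)^{-1/2}\sqrt\F,\qquad \rho_e|\xi_{ee}|=o(\sqrt\F).
\end{equation}
Write $\N=\N_1+\N_2+\N_3$, following the three terms of Lemma \ref{formula}.

\emph{The first term.} By Lemma \ref{decay} and (\ref{basic}), $\sum B_{eij}\xi_{ij}=V_e'''\xi_{ee}+O(\sqrt\F)$. Using (\ref{Hrough}), (\ref{cancel}) and (\ref{basic}), we get
\begin{equation}\label{N1}
\N_1=\sum_e\eta_e(V_e''')^2\xi_{ee}^2+o(\F).
\end{equation}

\emph{The third term.} By Lemma \ref{decay} and (\ref{basic}),
\[
\Theta'_{ijkl}\xi_{ij}\xi_{kl}=O\big(\kappa_*(\rho_i\rho_j\rho_k\rho_l)^{-1/2}\F\big).
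\]
This is $o(\F)$ if one of the sites is an edge, or if two of them are different vertices. Let $\xi_{[pq]}$ denote the block of $\xi$ belonging to the sites $p,q$. Then
\begin{equation}\label{N3}
\N_3=\sum_eV_e''''\xi_{ee}^2+\sum_v\N_v(\xi_{[vv]})+o(\F),
\end{equation}
where $\N_v$ is the curvature form of $c_1\wWP$ at $X_v$. It is positive definite by (F1).

\emph{The second term.} This is $\N_2=\sum H_{ef}B_{eil}B_{fkj}\xi_{ij}\xi_{kl}$. Call a summand \emph{exceptional} if $e=f=i=j$ or $e=f=k=l$. The summand with all six indices equal is
\[
\big(\eta_e(V_e''')^2+O(\rho_e^2)\big)\xi_{ee}^2=\eta_e(V_e''')^2\xi_{ee}^2+o(\F).
\]
Any other summand with $e=f=i=j$ is $O(\rho_e|\xi_{ee}|\,\kappa(k,l)|\xi_{kl}|)=o(\F)$, by Lemma \ref{decay} and (\ref{triangle}). The case $e=f=k=l$ is symmetric.

For the remaining summands we introduce the weights
\[
\mu_{ee}=\rho_e/\eta_e=V_e''',\qquad \mu_{ei}=\rho_i\,\kappa(e,i)\quad(i\neq e).
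\]
Lemma \ref{green}, the relation $H_{ee}\asymp\eta_e$ and (\ref{triangle}) give
\begin{equation}\label{weights}
H_{ef}\,\mu_{ei}\,\mu_{fj}=O\big(\rho_i\rho_j\kappa(i,j)\big)\qquad\text{unless }e=f=i=j.
\end{equation}
Let $D_e$ be the block diagonal matrix with the entry $V_e'''$ at the site $e$, the block $S_{L_es_v\bar s_v}(0)$ at each endpoint $v$ of $e$, and zero elsewhere. Then
\begin{equation}\label{diag}
D_{eil}=O\big(\sqrt{\mu_{ei}\mu_{el}}\big),\qquad B_{eil}-D_{eil}=o\big(\sqrt{\mu_{ei}\mu_{el}}\big).
\end{equation}
The first estimate is clear. If $i$ and $l$ have the same endpoint of $e$ as their site, the second is the limit in Lemma \ref{decay}. Otherwise $B_{eil}-D_{eil}=B'_{eil}$. By the same lemma, its ratio to $\sqrt{\mu_{ei}\mu_{el}}$ is
\[
O\Big(\kappa(i,l)\sqrt{\kappa(e,i)\kappa(e,l)/(\rho_i\rho_l)}\Big).
\]
This tends to zero if $i$ or $l$ is an edge, if their sites are different vertices, or if their common vertex is not an endpoint of $e$.

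By (\ref{weights}) and (\ref{diag}), replacing $B$ by $D$ in the summands that are not exceptional changes their sum by $o(\F)$. Call the new sum $\N_2'$, and group its terms by $e$, $f$ and the block $\xi_{[pq]}$. Here $p$ is $e$ or an endpoint of $e$, and $q$ is $f$ or an endpoint of $f$. The nonzero blocks of $D_e$ are positive definite by Lemma \ref{signs}(b), and $H_{ef}>0$. So each group is nonnegative and comparable to $H_{ef}\mu_{ep}\mu_{fq}|\xi_{[pq]}|^2$.

Given $p\neq q$, let $e$ and $f$ be the first and the last edge of a path that realizes $\kappa(p,q)$. For this choice, Lemma \ref{green} and $H_{ee}\asymp\eta_e$ show that the two sides of (\ref{weights}) are comparable. Hence, for some $c>0$,
\begin{equation}\label{N2}
\N_2=\sum_e\eta_e(V_e''')^2\xi_{ee}^2+\N_2'+o(\F),\qquad
c\sum_{p\neq q}\rho_p\rho_q\kappa(p,q)|\xi_{[pq]}|^2\leq\N_2'=O(\F).
\end{equation}

Adding (\ref{N1}), (\ref{N3}) and (\ref{N2}), and using (\ref{cancel}), we find
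\[
\N=\sum_e\frac{\eta_e''}{\eta_e^2}\xi_{ee}^2+\sum_v\N_v(\xi_{[vv]})+\N_2'+o(\F).
\]
The three main terms are nonnegative and $O(\F)$. They control, respectively, the entries $\xi_{ee}$, the blocks $\xi_{[vv]}$ and the off-diagonal blocks, each with its weight in $\F$. So $\N\asymp\F$.
\end{proof}

\subsection{The Constructed Map}

We now pass from the charts to the whole space. Choose a $\delta$-profile $\eta_\alpha$ for each $\Gamma$-orbit of curves. For $Y\in\T$, define
\[
\Gr(Y)=P(Y,\zeta),\qquad \zeta_\alpha=\tfrac12\big((V^0)'(L_\alpha)-V_\alpha'(L_\alpha)\big),\qquad \gr=\pr\circ\Gr .
\]
In other words, the new collar of $\alpha$ satisfies
\begin{equation}\label{rule}
\log|T_\alpha|^{-2}=V_\alpha'(L_\alpha).
\end{equation}
We have $\zeta_\alpha=0$ if $L_\alpha\geq\delta$, and $V_\alpha'\geq\pi/\sqrt\delta$ otherwise. So for small $\delta$ these maps are well defined, smooth and $\Gamma$-equivariant. Since $\zeta_\alpha$ is a function of $L_\alpha$, Lemma \ref{surgery} gives
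\begin{equation}\label{pull}
\Gr^*\Omega=\sqrt{-1}\,c_1\wWP .
\end{equation}

\begin{pro}\label{global}
There are $\delta_0>0$ and finitely many plumbing charts covering $\Mb\setminus\M$ such that the following holds for all $\delta$-profiles with $\delta\leq\delta_0$. The map $\gr$ is a diffeomorphism of $\T$, and $\omega=(\gr^{-1})^*\wWP$ is a $\Gamma$-invariant K\"ahler form with $\N>0$. In each chart, $c_1\omega=\sqrt{-1}\,\p\bar\p\Phi$, and we have
\[
\bg\asymp\sum\eta_e|dy_e|^2+|ds|^2,\qquad \N\asymp\F .
\]
\end{pro}

\begin{proof}
Fix a noded surface $X_0$. We claim that if $\delta$ is small and $\gr(Y)$ is close to $X_0$, then
\begin{equation}\label{agree}
\Gr(Y)=\sigma_\eta(\gr Y).
\end{equation}
Consider a sequence of profiles and points with $\delta\to0$ and $\gr(Y)\to X_0$. Since $\Mb$ is compact, after passing to a subsequence there are $\gamma\in\Gamma$ such that $\gamma Y$ converges to some $X_1$ in the augmented Teichm\"uller space. Surgery takes place only along curves that are being pinched, and $T_\alpha\to0$ for all such curves, by (\ref{rule}) and Lemma \ref{profile}. By Lemma \ref{recognize}, $\gamma\gr(Y)\to X_1$. So we may assume $X_1=X_0$.

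The point $X_0$ has a basis of neighborhoods that are invariant under its stabilizer and disjoint from their other translates. Hence $Y\to X_0$. By Lemma \ref{recognize} again, $\Gr(Y)$ eventually lies in $\Rl$ and has small positive coordinates $L_e$. By (\ref{dictionary}) and (\ref{rule}) it solves (\ref{critical}). The solution is unique, which proves the claim.

For each $X_0$, choose a neighborhood and a bound on $\delta$ for which (\ref{agree}) holds, together with the comparisons given by (\ref{metric}) and Proposition \ref{estimate}. Finitely many of these neighborhoods cover the boundary. If $Y$ has a curve with $L_\alpha\leq\delta$, then $\gr(Y)$ contains an essential annulus of modulus
\begin{equation}\label{modulus}
\frac{V_\alpha'(L_\alpha)}{4\pi}-O(1)\geq\frac1{4\sqrt\delta}-O(1),
\end{equation}
and so it has a very short geodesic. Thus for small $\delta_0$, either $\gr$ is the identity near $Y$, or $\gr(Y)$ lies in one of the charts.

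In the second case, (\ref{section}), (\ref{pull}) and (\ref{agree}) give $\gr^*(\sqrt{-1}\,\p\bar\p\Phi)=c_1\wWP$ near $Y$. The right side is nondegenerate, so $\gr$ is a local diffeomorphism everywhere.

For fixed profiles, the left side of (\ref{modulus}) tends to infinity as $L_\alpha\to0$. By Mumford's compactness criterion, $\gr$ induces a proper map of $\M$. Being equivariant, it is then proper on $\T$. So it is a covering map, and hence a diffeomorphism. The form $\omega$ equals $c_1^{-1}\sqrt{-1}\,\p\bar\p\Phi$ in the charts, and it equals $\wWP$ near every other point. The remaining assertions follow from the choice of the charts and (F1).
\end{proof}

\subsection{Proof of the Main Theorem}

Fix $\delta\leq\delta_0$ with $4\pi\sqrt\delta<\varepsilon$. By Lemma \ref{profile} there is a $k_0$ such that $\delta$-profiles of every order $k\geq k_0$ exist. Let $\eta_\alpha$ have order $k_\alpha$, and let $\omega$ be the K\"ahler form of Proposition \ref{global}. It equals $\wWP$ where the systole is at least $\varepsilon$, because $\gr$ is the identity near such points. It remains to extend $\omega$ over the boundary.

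Work in one of the charts, with orbifold coordinates $(u,s)$, where $t_e=u_e^{k_e}$. Since $1/\eta_e-k_e/L$ is smooth up to $L=0$,
\[
V_e(L)=-k_eL\log L+k_eL+\tilde V_e(L),
\]
where $\tilde V_e$ extends smoothly across $0$. Equation (\ref{critical}) can therefore be written as
\begin{equation}\label{smooth}
L_e=|u_e|^2\exp\big((\tilde V_e'(L_e)+S_{L_e})/k_e\big).
\end{equation}
Take a point at which $u_e=0$ exactly for $e\in E'$. Use (\ref{smooth}) for $e\in E'$ and (\ref{critical}) for the other edges. At the point, this system has a solution with $L_e=0$ for $e\in E'$; the other $L_e$ are found by maximizing, as before. The Jacobian in $L$ is block triangular. Its diagonal blocks are the identity and a negative definite matrix.

So the system has a smooth solution nearby. Off the divisor all its entries are positive, and hence it is $L(x)$. For $e\in E'$, equation (\ref{smooth}) gives
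\[
V_e(L_e)+L_e\log|t_e|^2=\tilde V_e(L_e)+k_eL_e-L_e\big(\tilde V_e'(L_e)+S_{L_e}\big).
\]
Thus $\Phi$ is smooth in $(u,s)$. Near the point we have $\eta_e\asymp L_e\asymp|u_e|^2$, with constants that now depend on the profiles. So $\bg\asymp|du|^2+|ds|^2$, and the extension is positive definite.

The extensions are invariant under the local groups and agree on overlaps, because this is true off the divisor. They define a smooth K\"ahler metric on $\Mb[\bk]$. We have $\N>0$ on $\M$, and so $\N\geq0$ everywhere by continuity. This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Theorem \ref{flat}]
Keep the same point. The components of the corresponding noded surface are given by the pieces $K$ of $E'$. Put $\eta_i=\eta_i'=1$ when $i$ is not an edge, and use the frame $\hat X_i=\sqrt{\eta_i}\,X_i$. By (\ref{lift}) and (\ref{metric}), its Gram matrix and the inverse of that matrix are bounded. In this frame, Proposition \ref{estimate} reads
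\begin{equation}\label{normalized}
\N(\xi)\asymp\sum_e\eta_e''\,\hat\xi_{ee}^{\,2}+\sum_{i,j}\eta_i'\eta_j'\,\kappa(i,j)\,|\hat\xi_{ij}|^2 .
\end{equation}
Approach the point along a sequence for which the frame converges. For $e\in E'$, the limit of $\hat X_e$ is a multiple of $\p/\p u_e$. If $i$ belongs to an inner variable of $K$, then $\hat X_i$ tends to a vector tangent to the Teichm\"uller space of that component. This follows from (\ref{lift}), Proposition \ref{generating}(b), and the fact that $\p_{y_e}\to0$ for $e\in E'$.

The numbers $\eta_e'$ and $\eta_e''$ have finite positive limits, and $\eta_e\to0$ exactly for $e\in E'$. So $\kappa(i,j)$ has a positive limit exactly when the sites of $i$ and $j$ are sites of one piece, that is, when their summands are linked. Passing to the limit in (\ref{normalized}) gives the kernel.

If $d=2$, a noded surface has one node, which lies on every component, or two nodes, which lie on a common component and leave no moduli. So all nonzero summands are linked, and $\N>0$ on the compact orbifold. If $d\geq3$, there is a surface with one separating node whose two components both have moduli. These two summands are not linked, and a vector from each spans a flat plane.
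\end{proof}

\section{Groups and Closed Manifolds}

\begin{proof}[Proof of Corollary \ref{group}]
A complete Riemannian orbifold of nonpositive curvature is developable, by a theorem of Gromov (\cite[III.$\mathcal G$.2.15--2.16]{BH}). So the universal cover $\widetilde N$ of $\Mb[\bk]$ is a complete simply connected K\"ahler manifold of nonpositive curvature. It is CAT(0) and diffeomorphic to $\mathbb R^{2d}$. The squared distance from a point is a smooth strictly convex exhaustion. It is therefore strictly plurisubharmonic, and $\widetilde N$ is Stein.

The group $\Gamma/\Gamma[\bk]$ acts on $\widetilde N$ properly and cocompactly by isometries. (When $(g,n)=(2,0)$, the hyperelliptic involution acts trivially, which affects neither property.) As $\widetilde N$ is contractible and the stabilizers are finite, the rational cohomology of the group is that of the quotient space $\Mb$.
\end{proof}

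When $\bk$ is constant, we may use one profile for all curves. The metric is then invariant under permutations of the punctures. So the quotient of the full mapping class group by $\Gamma[\bk]$ is a CAT(0) group as well.

\begin{proof}[Proof of Corollary \ref{manifold}]
The metric lifts to $N$. It has rank one, because all sectional curvatures are negative at the points over $\M$.

For rigidity we follow Siu (\cite{Si}). Let $N'$ be a compact K\"ahler manifold, and let $f:N'\to N$ be a homotopy equivalence. By \cite{ES} we may take $f$ harmonic. It has degree $\pm1$, so it has rank $2d\geq4$ on a nonempty open set that maps to the part of $N$ over $\M$. In Siu's terminology, $\N\geq0$ implies that the curvature is strongly seminegative, and $\N>0$ implies that it is strongly negative. His Bochner formula then shows that $\p f=0$ or $\bar\p f=0$ on a nonempty open set. By his unique continuation argument, the same holds on all of $N'$.

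After conjugating $N'$ if necessary, $f$ is holomorphic. It contracts no subvariety of positive dimension, since such a subvariety is nonzero in homology. So $f$ is finite of degree one, and hence biholomorphic.

Finally let $d\geq3$. Consider the divisor of a separating node whose two sides both have moduli. A branch of its preimage in $\widetilde N$ is the fixed set of a rotation $u_e\mapsto e^{2\pi\sqrt{-1}/k_e}u_e$. So it is totally geodesic, complete and simply connected. On it $t_e=L_e=0$, and by Proposition \ref{generating}(b) the potential $\Phi$ is a sum of two functions, one for each side of the node. By de Rham's theorem the branch is a product of two Hadamard manifolds of positive dimension. It therefore contains a flat plane, and $\pi_1(N)$ is not Gromov hyperbolic.

A compact locally symmetric space homotopy equivalent to $N$ would be aspherical, and so nonpositively curved. The rank of a closed nonpositively curved manifold depends only on its fundamental group (\cite{BE}), so this space would have rank one. It would then be negatively curved, and $\pi_1(N)$ would be hyperbolic. This is a contradiction.
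\end{proof}

\end{document}
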